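\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{q}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{Rmk}{Remark}
\newtheorem*{Rmks}{Remarks}
\newtheorem{claim}{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\x}{\times}
\newcommand{\wo}{\setminus}
\newcommand{\area}{\operatorname{area}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Bl}{\operatorname{Bl}}
\renewcommand{\phi}{\varphi}

\begin{document}

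\title[Symplectically rigid Cantor sets]{Symplectic nonsqueezing, barriers, and nondisplaceability for Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Gromov's nonsqueezing theorem holds for certain sets of topological dimension zero. For $n\geq2$ and $r<R$ the symplectic cylinder of radius $R$ in $\R^{2n}$ contains a Cantor set that no symplectomorphism maps into the cylinder of radius $r$. This set lowers the Gromov width of every ball containing it by at least $\pi r^2$. We also construct Cantor sets of small volume that are smoothly, but not Hamiltonianly, displaceable.

The proofs use a version of Antoine's necklace that every spanning disk meets in a set of definite area. We estimate this area by counting reflections in the holonomy of flat vector bundles.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Main results}\label{sec:main}

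How small can a subset of a symplectic manifold be and still be rigid? Y.~Guggisberg and F.~Ziltener investigate this in \cite{GZ}, building on \cite{SZ1,SZ2}. Their notion of size is Hausdorff dimension. They prove that a bounded countably $n$-rectifiable subset of $\R^{2n}$ with vanishing $n$-dimensional Hausdorff measure has displacement energy zero and can be squeezed arbitrarily. They read this as support for the principle that rigidity begins in the middle dimension. Here we test that principle against the topological notion of dimension.

\begin{q}\label{q:main}
What is the least covering dimension of a symplectically rigid compact subset of a $2n$-dimensional symplectic manifold?
\end{q}

Three kinds of rigidity appear in \cite{GZ}: a set may resist squeezing, it may be a barrier, or it may resist displacement. Apart from examples that rest on volume or on topology alone, the rigid sets that we know from the literature have covering dimension at least $n$. We show that for each of the three kinds the answer to Question \ref{q:main} is zero.

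By a \emph{Cantor set} we mean a nonempty, compact, totally disconnected subset of a manifold that has no isolated points.

\subsection*{Nonsqueezing for a Cantor set}
We write $B^m_r$ for the open ball of radius $r$ around $0$ in $\R^m$, and $Z_r:=B^2_r\x\R^{2n-2}$ for the symplectic cylinder.

\begin{thm}[nonsqueezable Cantor set]\label{thm:squeeze}
Let $n\geq2$ and $0<r<R$. There exists a Cantor set $A\subset Z_R$ with the following property. If a smooth embedding $\phi:Z_R\to\R^{2n}$ is symplectic on some neighbourhood of $A$, then $\phi(A)\not\subset Z_r$.

In particular, no symplectomorphism of $\R^{2n}$ maps $A$ into $Z_r$.
\end{thm}

\begin{Rmks}[sharpness, hypotheses]
\begin{enumerate}[(i)]
\item The condition $r<R$ is sharp, since $A\subset Z_R$. The theorem contains M.~Gromov's result \cite{Gro85} that $Z_R$ does not symplectically embed into $Z_r$.
\item Both hypotheses on $\phi$ are needed. A linear volume-preserving map takes $A$ into $Z_r$. So does a symplectic embedding of a small neighbourhood of $A$, see Proposition \ref{prop:flex} below. What is obstructed is a map that is symplectic near $A$ and also respects the way in which $A$ is knotted. Our notion of squeezing thus differs from the one in \cite{GZ}, where maps need only be defined near the set.
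\item Our set has positive Lebesgue measure. The theorem therefore says nothing about the thresholds for Hausdorff dimension studied in \cite{GZ}.
\end{enumerate}
\end{Rmks}

\subsection*{Cantor sets as barriers}
The \emph{Gromov width} of a symplectic $2n$-manifold is the supremum of the numbers $\pi s^2$ for which $B^{2n}_s$ symplectically embeds into it. A closed subset is a \emph{barrier} iff removing it lowers this width, see \cite{Bir}.

\begin{thm}[Cantor barrier]\label{thm:barrier}
The set $A$ in Theorem \ref{thm:squeeze} can be chosen such that the following holds. For every $\rho$ with $A\subset B^{2n}_\rho$, the Gromov width of $B^{2n}_\rho\wo A$ is at most $\pi(\rho^2-r^2)$.
\end{thm}

Volume alone gives a loss of width that tends to $0$ as $\rho\to\infty$. The loss in Theorem \ref{thm:barrier} is independent of $\rho$. It equals the loss that Gromov's two-ball theorem \cite{Gro85} gives for a solid ball of radius $r$.

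\subsection*{Nondisplaceable Cantor sets}

\begin{thm}[nondisplaceable Cantor set]\label{thm:displ}
Let $n\geq2$ and $\eps>0$. There exist a closed symplectic manifold $M$ of dimension $2n$ and a Cantor set $A\subset M$, such that:
\begin{enumerate}[(i)]
\item The volume of $A$ is less than $\eps$ times the volume of $M$.
\item Some smooth isotopy of $M$ displaces $A$ from itself.
\item No Hamiltonian diffeomorphism of $M$ displaces $A$ from itself.
\end{enumerate}
\end{thm}

We may take $M$ to be the product of a small blow-up of $\CP^2$ and a torus.

\subsection*{Cantor sets that absorb area}
All three theorems come from one Riemannian statement. Let $X$ be a Riemannian manifold without boundary. For a smooth map $u$ from a compact surface to $X$ and a Borel set $A\subset X$, we denote by
\[\area_A(u)\]
the integral of the two-dimensional Jacobian of $u$ over $u^{-1}(A)$. This number depends only on the metric at the points of $A$. For a 2-form $\eta$ we denote by $\Vert\eta\Vert$ its pointwise comass, i.e., the maximum of $|\eta(a,b)|$ over orthonormal pairs $a,b$. We write $\om_0$ for the area form of $\R^2$ and $|Q|$ for the area of $Q\subset\R^2$.

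\begin{defi}[tube, piercing]\label{defi:tube}
Let $f:X\to\R^2$ be smooth and $Q\subset\R^2$ a closed square. We call $T:=f^{-1}(Q)$ a \emph{tube} iff it is compact. Let $\Sigma\subset S^2$ be a compact subsurface with boundary. A smooth map $u:\Sigma\to X$ \emph{pierces} $T$ iff $u(\partial\Sigma)\cap T=\emptyset$ and $f\circ u|_{\partial\Sigma}$ has odd total winding number around $Q$.
\end{defi}

Suppose that $\Vert f^*\om_0\Vert\leq\kappa$ on $T$. Then every piercing map satisfies $\area_T(u)\geq|Q|/\kappa$. Almost the same bound holds for a totally disconnected subset of $T$.

\begin{thm}[area in a totally disconnected set]\label{thm:area}
Let $T=f^{-1}(Q)$ be a tube, $\kappa>0$, and $\Vert f^*\om_0\Vert\leq\kappa$ on $T$. For every $c<|Q|/\kappa$ there exists a compact totally disconnected set $A\subset T$, such that
\[\area_A(u)\geq c\]
for every map $u$ that pierces $T$.
\end{thm}

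\begin{Rmk}[genus zero]
It is essential that $\Sigma$ has genus zero. If $A\subset\R^m$ is compact and totally disconnected and $m\geq3$, then $H_1(\R^m\wo A)=0$ by Alexander duality. Hence every loop in the complement bounds a surface that misses $A$.
\end{Rmk}

Our set is a relative of Antoine's necklace. L.~Antoine replaces a solid torus by a closed chain of short rings, and then repeats this inside each ring. A meridian disk has to cut the chain twice. However, four strands share the cross-section at the places where two rings clasp. In this count half of the area is lost in each generation, and nothing remains in the limit.

We use $k$ parallel chains whose clasps lie at different places. Then $2k$ strands must be cut, while at most $2k+2$ strands share any cross-section. Letting $k$ grow makes the losses summable.

To count the cuts through many generations and in every dimension, we build a flat vector bundle of large rank $N$ on the complement of the strands. Its holonomy is a reflection around each strand and $-\id$ around the original tube. Since $-\id$ is not a product of fewer than $N$ reflections, a piercing map makes at least $N$ cuts.

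For Theorem \ref{thm:squeeze} we arrange $2n-1$ tubes around a torus of codimension one. A cup product argument shows that some member of Gromov's family of holomorphic spheres contains two disjoint disks that pierce one of these tubes. The spheres need to be holomorphic for the given structure only near the Cantor set.

\subsection*{Conclusion and open questions}
Small covering dimension does not imply symplectic flexibility. The rigidity found here is also invisible to Hofer's metric, since a Cantor set can follow any Hamiltonian motion at arbitrarily small cost (Proposition \ref{prop:flex}). It arises from the fundamental group of the complement, combined with the fact that Gromov's curves are spheres.

We do not know whether the set in Theorem \ref{thm:squeeze} can have Lebesgue measure zero. Nor do we know whether it can be placed in $B^{2n}_R$ for every $r<R$.

\subsection*{Organization of this article}
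Section \ref{sec:rel} discusses earlier work and records the flexibility properties of Cantor sets. Section \ref{sec:proofs} proves Theorems \ref{thm:squeeze}, \ref{thm:barrier}, and \ref{thm:displ}, assuming Theorem \ref{thm:area}, and then proves that theorem. Section \ref{sec:flex} proves the flexibility statement. The appendix derives the standard facts about holomorphic spheres that we use.

\section{Related results}\label{sec:rel}

\subsection*{Results related to Theorems \ref{thm:squeeze}, \ref{thm:barrier}, and \ref{thm:displ}}
Closed Lagrangian submanifolds of $\R^{2n}$ have positive displacement energy, by Yu.~Chekanov's theorem \cite{Che}. Hence no symplectomorphism maps them into a sufficiently thin cylinder. J.~Swoboda and F.~Ziltener \cite{SZ2} found an $n$-dimensional compact set no neighbourhood of which symplectically embeds into $Z_1$.

P.~Biran \cite{Bir} discovered Lagrangian barriers, and \cite{SSVZ} treats the size of barriers in dimension four. P.~Haim-Kislev, R.~Hind, and Y.~Ostrover \cite{HKHO} constructed barriers from symplectic subspaces of codimension two. All these sets have covering dimension at least $n$.

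The next proposition shows that Cantor sets are flexible in two of the usual senses. For a compactly supported $H:[0,1]\x M\to\R$ we denote its Hamiltonian flow by $\phi_H^t$ and set $\Vert H\Vert:=\int_0^1(\max H_t-\min H_t)\,dt$.

\begin{prop}[flexibility of Cantor sets]\label{prop:flex}
Let $A$ be a compact totally disconnected subset of a symplectic manifold $M$, and let $\eps>0$.
\begin{enumerate}[(i)]
\item For every compactly supported $H$ there is a compactly supported $H'$ with $\Vert H'\Vert<\eps$ and $\phi_{H'}^t=\phi_H^t$ on $A$ for all $t$.
\item If $M=\R^{2n}$ with $n\geq2$, then some neighbourhood of $A$ symplectically embeds into $Z_\eps$.
\end{enumerate}
\end{prop}

Part (i) is elementary and may be known. It implies that $A$ is \emph{weightless} in the sense of M.~Usher \cite{Ush}. In particular, the set in Theorem \ref{thm:squeeze} has displacement energy zero. U.~Hamenst\"adt \cite{Ham} earlier gave a starshaped domain whose displacement energy is strictly smaller than its cylindrical capacity.

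\subsection*{Results related to Theorem \ref{thm:area}}
Cantor sets that meet every disk spanning a given loop go back to Antoine \cite{Ant}. W.~Blankinship \cite{Bla} obtained them in higher dimensions by taking products with tori and forming chains in one direction at a time. We use this idea. V.~Krushkal \cite{Kru} used related sets to obstruct displacement by small isotopies.

Lower bounds on the number of strands that a meridian disk must cut have been used in quasiconformal geometry, see \cite{FS,HW}. Representations that send meridians to reflections are a known tool for bounding the meridional rank of a link, see \cite{BBK}. The cup product argument in Claim \ref{claim:loop} is of Lusternik--Schnirelmann type; Gromov uses such arguments for fibres of maps from tori in \cite{Gro10}. To our knowledge, the nearly lossless area bound of Theorem \ref{thm:area} and the use of wild Cantor sets to obstruct symplectic maps are new.

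\section{Proofs of the main results}\label{sec:proofs}

We apply Theorem \ref{thm:area} by way of the following remark.

\begin{rmk}[spheres, disks, and isolated points]\label{rmk:use}
\begin{enumerate}[(i)]
\item\label{rmk:use:pierce} Let $X$ be an open subset of a manifold $M$, and let $\Delta$ be $S^2$ or a closed disk in $S^2$. Let $u:\Delta\to M$ be smooth with $u(\partial\Delta)\cap T=\emptyset$. Suppose that $u$ has odd intersection number with a regular fibre $f^{-1}(y)$, where $y\in\Int Q$. Choose a compact subsurface $\Sigma\subset u^{-1}(X)\wo\partial\Delta$ whose interior contains $u^{-1}(T)$. Then $u|_\Sigma$ pierces $T$.
\item\label{rmk:use:Cantor} A finite union of compact totally disconnected sets is totally disconnected. By the Cantor--Bendixson theorem, removing countably many points from such a set leaves a Cantor set or the empty set. This does not change $\area_A(u)$, since the Jacobian of $u$ vanishes almost everywhere on the preimage of a point.
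\end{enumerate}
\end{rmk}

\subsection*{Proofs of Theorems \ref{thm:squeeze} and \ref{thm:barrier}}
Let $M$ be a closed connected manifold of dimension $m$. A \emph{sweepout} of $M$ consists of a smooth $S^2$-bundle $\mathcal S\to P$ over a closed manifold of dimension $m-2$ and a smooth map $\ev:\mathcal S\to M$ of odd degree. Its \emph{members} are the restrictions of $\ev$ to the fibres.

\begin{prop}[sweepouts]\label{prop:sweep}
Let $n\geq2$ and $0<r<R$. There exist a Cantor set $A\subset Z_R$ and a compatible almost complex structure $J_0$ on $Z_R$ with the following property. Let $M$ be a closed connected manifold that contains $Z_R$ as an open subset. Then every sweepout of $M$ has a member $u$ with
\[\area_A(u)\geq\pi r^2,\]
where area is measured with the metric $\om(\cdot,J_0\cdot)$ of $Z_R$.
\end{prop}

We will use holomorphic spheres in the following manifolds $M$ and homology classes $B$.
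\begin{enumerate}[(a)]
\item $M=S^2\x\T^{2n-2}$ with a product form, and $B=[S^2\x\mathrm{pt}]$.
\item $M=\CP^n$ with a multiple of the Fubini--Study form, and $B$ is the class of a line.
\item $M=\Bl_\delta\x\T^{2n-4}$ and $B=[\mathcal E\x\mathrm{pt}]$, where $1/\delta\geq2$ is an integer. Here $\Bl_\delta$ is the blow-up of $\CP^2$ obtained from the shell $\{\delta\leq\pi|z|^2\leq1\}\subset\C^2$ by collapsing the Hopf circles in its boundary. The inner boundary becomes the exceptional sphere $\mathcal E$, which has area $\delta$.
\end{enumerate}
All almost complex structures below are compatible with the symplectic form. A \emph{$J$-sphere} is a $J$-holomorphic map $S^2\to M$ in the class $B$. Its area in the metric $\om(\cdot,J\cdot)$ equals $\om(B)$.

\begin{lemma}[holomorphic spheres]\label{le:spheres}
\begin{enumerate}[(i)]
\item In all three cases, suppose that $J_k\to J$ in $C^\infty$ and $u_k$ is a $J_k$-sphere. Then, after reparametrization, a subsequence converges in $C^\infty$ to a $J$-sphere.
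\item In case (a), for a dense set of $J$ there is a sweepout by $J$-spheres.
\item In case (b), for a dense set of pairs $(J,x)$ with $x\in M$ there is a sweepout by $J$-spheres through $x$.
\item In case (c), there is a $J$-sphere for every $J$.
\end{enumerate}
\end{lemma}

This lemma is standard; see the appendix. Combining it with Proposition \ref{prop:sweep} gives the next statement.

\begin{lemma}[a sphere with large area in $A$]\label{le:large}
Let $A,J_0$ be as in Proposition \ref{prop:sweep}, and $M$ as in (a) or (b). Let $\psi:Z_R\to M$ be a smooth embedding that is symplectic near $A$. Let $J$ agree with $\psi_*J_0$ near $\psi(A)$. Then there is a $J$-sphere $u$ with $\area_{\psi(A)}(u)\geq\pi r^2$. In case (b) we may require $u$ to pass through any given point $x$.
\end{lemma}

\begin{proof}
We measure all areas with the metric $\om(\cdot,J\cdot)$. Near $\psi(A)$ it is the push-forward of the metric in Proposition \ref{prop:sweep}. Choose $J_k\to J$, and in case (b) also $x_k\to x$, from the dense sets in Lemma \ref{le:spheres}. Proposition \ref{prop:sweep} gives $J_k$-spheres $u_k$, through $x_k$ in case (b), with $\area_{\psi(A)}(u_k)\geq\pi r^2$.

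By Lemma \ref{le:spheres}(i) we may assume that $u_k$ converges smoothly to a $J$-sphere $u$. The Jacobians converge uniformly, and $\psi(A)$ is closed. Hence Fatou's lemma gives
\[\area_{\psi(A)}(u)\geq\limsup_k\area_{\psi(A)}(u_k)\geq\pi r^2.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:squeeze}]
Let $A$ be as in Proposition \ref{prop:sweep}. Suppose that $\phi$ is as in the theorem and $\phi(A)\subset Z_r$. By compactness there are $s<r$ and $a>0$ with
\[\phi(A)\subset U:=B^2_s\x(-a,a)^{2n-2}.\]
We regard $U$ as an open subset of $M:=S^2\x(\R/2a\Z)^{2n-2}$, where the sphere has area $\pi s^2$. Choose a diffeomorphism $\chi:\R^{2n}\to U$ that is the identity near $\phi(A)$. Then $\psi:=\chi\circ\phi:Z_R\to M$ is a smooth embedding that is symplectic near $A$.

Choose $J$ on $M$ equal to $\psi_*J_0$ near $\psi(A)$. Lemma \ref{le:large} gives a $J$-sphere of area at least $\pi r^2$. But every $J$-sphere has area $\pi s^2<\pi r^2$. This contradiction proves the theorem.
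\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:barrier}]
We use the same set $A$. We regard $B^{2n}_\rho$ as an open subset of $\CP^n$, whose lines have area $\pi\rho^2$. Let $\psi$ be the restriction to $Z_R$ of a diffeomorphism $\R^{2n}\to B^{2n}_\rho$ that is the identity near $A$.

Let $\iota:B^{2n}_s\to B^{2n}_\rho\wo A$ be a symplectic embedding and $s'<s$. Choose $J$ equal to $J_0$ near $A$, and equal to the push-forward of the standard complex structure near the closure of $\iota(B^{2n}_{s'})$. By Lemma \ref{le:large} some $J$-sphere through $\iota(0)$ has area at least $\pi r^2$ in $A$. By Lelong's inequality it has area at least $\pi s'^2$ in $\iota(B^{2n}_{s'})$. These two sets are disjoint, so $r^2+s'^2\leq\rho^2$. Letting $s'\to s$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sweep}]
Let $m:=2n$ and
\[\Omega:=(-1,1)\x(0,1)\x\R^{m-2},\]
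with coordinates $(q,p,z)$ and the standard structures. An open disk is symplectomorphic to an open rectangle of the same area. Thus, after rescaling, we may replace $Z_R$ by $\Omega$ and $\pi r^2$ by an arbitrary number $c\in(0,2)$. We choose $\delta\in(0,\frac12)$ such that
\begin{equation}\label{eq:delta}
\frac{(1-2\delta)^2}{1+\delta}>\frac c2.
\end{equation}

\emph{Step 1: a thickened torus.} Let $Q^-:=[-1+\delta,-\delta]\x[\delta,1-\delta]$. Choose an open annulus in $\big((-1,0)\x(0,1)\big)\wo Q^-$ that goes once around $Q^-$. Give it coordinates $(\theta_0,\varrho)\in\R/\Z\x(-1,1)$.

The torus $\T^{m-2}$ embeds into $\R^{m-1}$ as a hypersurface. We may therefore embed $\T^{m-2}\x(-2,2)$ as an open subset of $(-1,1)\x B^{m-2}_1$, whose coordinates we call $(\varrho,z)$. Taking the product with the $\theta_0$-circle, we get an open set
\[C\cong\T^{m-1}\x(-2,2)\]
in $\Omega$, with coordinates $(\theta_0,\ldots,\theta_{m-2},h)$. The functions $\theta_1,\ldots,\theta_{m-2},h$ depend on $(q,p)$ only through $\varrho$. We set $C':=\{|h|<\frac12\}\subset C$.

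\emph{Step 2: the tubes.} Choose a smooth proper function $g:\R^{m-2}\to[0,\infty)$ that vanishes on $B^{m-2}_1$. On $X_0:=\{q^2+g(z)>0\}\subset\Omega$ we define
\[f_0:=\Big(\sqrt{q^2+g(z)},\,p\Big),\qquad Q_0:=[\delta,1-\delta]^2.\]
For $i=1,\ldots,m-2$, on $X_i:=\{|\theta_i|<\frac14,\ h\neq0\}\subset C$ we define
\[f_i:=\big(4\theta_i,\,4(|h|-1)\big),\qquad Q_i:=\big[-\tfrac12,\tfrac12\big]^2.\]
The sets $T_i:=f_i^{-1}(Q_i)$ are compact and disjoint from $C'$. They are allowed to meet each other. They have the following property:
\begin{itemize}
\item[$(*)$] Some regular fibre of $f_i$ over $\Int Q_i$ bounds a compact hypersurface $H_i\subset\Omega$. For every loop in $C'$, its intersection number with $H_i$ is congruent modulo 2 to its degree in $\theta_i$.
\end{itemize}
For $i\geq1$ we take $H_i:=\{\theta_i=0,\ |h|\leq1\}$. For $i=0$ we choose a regular value $(y_1,y_2)\in\Int Q_0$ and take $H_0:=\{q^2+g(z)\leq y_1^2,\ p=y_2\}$. Over $B^{m-2}_1$ this is the product of that ball with a segment. The segment joins a point of $Q^-$ to a point outside the annulus, which gives $(*)$.

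The coefficient of $dq\wedge dp$ in $f_0^*\om_0$ has absolute value at most 1. For $i\geq1$ the coefficient of $dq\wedge dp$ in $f_i^*\om_0$ vanishes, since $f_i$ depends on $(q,p)$ only through $\varrho$. We now transport $C$ and all tubes by the map $(q,p,z)\mapsto(q,p,\Lambda z)$, keeping the notation. This multiplies all the other coefficients by $\Lambda^{-1}$ or $\Lambda^{-2}$. For large $\Lambda$ we therefore have
\[\Vert f_i^*\om_0\Vert\leq1+\delta\quad\text{on }T_i,\qquad i=0,\ldots,m-2.\]
Moreover, $|Q_i|\geq(1-2\delta)^2$. By \eqref{eq:delta}, Theorem \ref{thm:area}, and Remark \ref{rmk:use}\eqref{rmk:use:Cantor}, there is a Cantor set $A\subset\bigcup_iT_i$ such that
\begin{equation}\label{eq:half}
\area_A(u)\geq c/2\quad\text{whenever $u$ pierces one of the $T_i$.}
\end{equation}

\emph{Step 3: finding a member.} Let $\ev:\mathcal S\to M$ be a sweepout, with base $P$.

\begin{claim}\label{claim:loop}
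There are a member $u$, an index $i$, and a smoothly embedded circle $\gamma\subset S^2$, such that $u(\gamma)\subset C'$ and $\theta_i\circ u|_\gamma$ has odd degree.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:loop}]
Let $O:=\ev^{-1}(C')$. Let $\alpha_i\in H^1(O;\Z_2)$ be the pullback under $\theta_i\circ\ev$ of the generator of $H^1(\R/\Z;\Z_2)$. Choose a regular value $h_0$ of $h\circ\ev$ on $O$. Then $W:=\ev^{-1}(\{h=h_0\})$ is a closed manifold of dimension $m-1$. It maps to the torus $\{h=h_0\}$ with odd degree. Hence
\begin{equation}\label{eq:cup}
\alpha_0\smile\cdots\smile\alpha_{m-2}\neq0\quad\text{on }W.
\end{equation}

Suppose that the claim is false. For $x\in P$ the set $O_x:=O\cap\mathcal S_x$ is open in a sphere, so its first homology is generated by embedded circles. Thus all $\alpha_i$ vanish on $O_x$.

Trivialize $\mathcal S$ near $x$. Since $W$ is compact, there are a ball $V$ around $x$ and an open set $O'\subset O_x$ with
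\[W\cap\mathcal S|_V\subset V\x O'\subset O.\]
Therefore all $\alpha_i$ vanish on $W\cap\mathcal S|_V$.

Since $\dim P=m-2$, we can cover $P$ by $m-1$ open sets $V_0,\ldots,V_{m-2}$, each of which is a disjoint union of open subsets of such balls. (Take a fine triangulation. Let $V_i$ be the union of the open stars, in the barycentric subdivision, of the barycentres of the $i$-simplices.) The class $\alpha_i$ vanishes on $W\cap\mathcal S|_{V_i}$, and these open sets cover $W$. Hence the product of the $\alpha_i$ vanishes on $W$, contradicting \eqref{eq:cup}.
\end{proof}

The circle $\gamma$ divides $S^2$ into two disks. By $(*)$, the restriction of $u$ to either disk has odd intersection number with $\partial H_i$. By Remark \ref{rmk:use}\eqref{rmk:use:pierce} and \eqref{eq:half}, each disk has area at least $c/2$ in $A$. Hence $\area_A(u)\geq c$. This proves Proposition \ref{prop:sweep}.
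\end{proof}

\begin{Rmk}[Lebesgue measure]
For every $z\in B^{m-2}_\Lambda$, a large disk in $(-1,0)\x(0,1)\x\{z\}$ pierces $T_0$. By \eqref{eq:half} and Fubini's theorem, $A$ has positive Lebesgue measure.
\end{Rmk}

\subsection*{Proof of Theorem \ref{thm:displ}}
Let $M$ be as in case (c), with $\delta<\eps/2$. On the part of the shell where $\pi|z_1|^2<\delta$ we have $z_2\neq0$. There we use the coordinates
\[w:=z_1\bar z_2/|z_2|,\qquad s:=\pi|z|^2,\qquad\theta:=\arg(z_2)/2\pi.\]
In these coordinates the symplectic form is the sum of the area form in $w$ and $ds\wedge d\theta$. The Hopf action changes only $\theta$. Hence this part of $\Bl_\delta$ is the symplectic product of an open disk of area $\delta$ and a sphere of area $1-\delta$. The sphere $\mathcal E$ meets each $\{w\}\x S^2$ transversely in one point.

We identify the disk with an open square $D$ of area $\delta$, and obtain an open subset
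\[X:=D\x S^2\x\T^{2n-4}\subset M.\]
Its share of the volume is $2\delta/(1+\delta)<\eps$. Give $X$ a product complex structure $J_X$ that is standard on $D$. Let $f:X\to D$ be the projection, so that $\Vert f^*\om_0\Vert=1$. Let $Q\subset D$ be a closed square of area $3\delta/4$.

By Theorem \ref{thm:area} and Remark \ref{rmk:use} there is a Cantor set $A\subset f^{-1}(Q)$ such that
\begin{equation}\label{eq:23}
\area_A(u)\geq2\delta/3\quad\text{for every smooth $u:S^2\to M$ in the class $B$.}
\end{equation}
This set satisfies (i). It satisfies (ii), since a compactly supported smooth isotopy of $D$ displaces $Q$.

Suppose that a Hamiltonian diffeomorphism $\phi$ displaces $A$. Choose $J$ equal to $J_X$ near $A$ and to $\phi_*J_X$ near $\phi(A)$. Lemma \ref{le:spheres}(iv) gives a $J$-sphere $u$, whose area is $\delta$. Both $u$ and $\phi^{-1}\circ u$ represent $B$. By \eqref{eq:23}, $u$ has area at least $2\delta/3$ in each of the disjoint sets $A$ and $\phi(A)$. This contradiction proves (iii). \qed

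\subsection*{Proof of Theorem \ref{thm:area}}
From now on $S^1:=\R/\Z$, with coordinate $t$, and $(x,y)$ are the coordinates of $\R^2$. A \emph{flat bundle} is a real vector bundle with a flat orthogonal connection. A \emph{reflection} is an orthogonal map whose fixed space is a hyperplane. For a closed square $Q$ we denote by $\mu_Q$ the flat line bundle over $\R^2\wo\Int Q$ with holonomy $-1$. We omit pullbacks under projections from the notation.

The following lemma describes one generation of the necklace.

\begin{lemma}[necklace with small loss]\label{le:neck}
Let $Q\subset\R^2$ be a closed square and $\eps\in(0,1)$. There exist a positive integer $N$, a closed square $Q'$, a closed 1-manifold $L$, and a smoothly embedded copy
\[K\cong L\x Q'\quad\text{in}\quad S^1\x\Int Q,\]
with projection $\nu:K\to Q'$, such that:
\begin{enumerate}[(i)]
\item\label{neck:area} $N|Q'|\geq(1-\eps)|Q|$.
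\item\label{neck:short} Each component of $K$ projects into an arc of $S^1$ of length less than $\eps$.
\item\label{neck:form} We have $\nu^*\om_0=v\,\om_0+dt\wedge\beta$, where $\beta=\beta_1dx+\beta_2dy$, $|v|\leq1$, and $|\beta|\leq\eps$.
\item\label{neck:flat} There is a flat bundle $F$ of rank $N$ over $(S^1\x\R^2)\wo\Int K$. Its holonomy along each loop $\{l\}\x\partial Q'$ is a reflection. Over $S^1\x(\R^2\wo\Int Q)$ it is isomorphic to $\mu_Q\otimes\R^N$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:area}]
Choose $\eta\in(0,1)$ with $(1-\eta)|Q|/(\kappa+\eta)\geq c$. Choose finitely many smooth functions $X\to\R$ that separate the points of $T$. Let $t_1,t_2,\ldots:X\to S^1$ be a sequence in which each of these functions, reduced modulo $\Z$, occurs infinitely often.

\emph{Step 1: the construction.} We work in the model spaces $Y_j:=(S^1)^j\x\R^2$. Inductively we define a square $Q_j$, a closed manifold $L_j$, and a subset
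\[\mathcal T_j\cong L_j\x Q_j\quad\text{of}\quad Y_j,\qquad\text{with projection }\Pi_j:\mathcal T_j\to Q_j.\]
We transfer these to $X$ by setting
\[\Phi_j:=(t_j,\ldots,t_1,f):X\to Y_j,\qquad T_j:=\Phi_j^{-1}(\mathcal T_j),\qquad f_j:=\Pi_j\circ\Phi_j|_{T_j}.\]
No transversality is needed here. The differential $df_j=d\Pi_j\circ d\Phi_j$ is defined and continuous on $T_j$.

We start with $\mathcal T_0:=Q_0:=Q$, a point $L_0$, and $N_0:=1$. Thus $T_0=T$. Given the data for $j-1$, choose $\eps_j\in(0,2^{-j}\eta]$ so small that
\begin{equation}\label{eq:epsj}
\eps_j\,|dt_j|\,|df_{j-1}|\leq2^{-j}\eta\quad\text{on }T_{j-1}.
\end{equation}
Apply Lemma \ref{le:neck} to $Q_{j-1}$ and $\eps_j$, obtaining $N,Q',L,K,\nu,F$. Inside
\[S^1\x\mathcal T_{j-1}\cong L_{j-1}\x(S^1\x Q_{j-1})\]
we define $\mathcal T_j:=L_{j-1}\x K$. We set $Q_j:=Q'$, $L_j:=L_{j-1}\x L$, and $N_j:=N_{j-1}N$.

The sets $T_j$ are compact and nested, and $f_j=\nu\circ(t_j,f_{j-1})$. By Lemma \ref{le:neck}\eqref{neck:form} and \eqref{eq:epsj}, on $T_j$ we have $\Vert f_j^*\om_0\Vert\leq\Vert f_{j-1}^*\om_0\Vert+2^{-j}\eta$. Together with Lemma \ref{le:neck}\eqref{neck:area}, this gives
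\begin{equation}\label{eq:bounds}
\Vert f_j^*\om_0\Vert\leq\kappa+\eta\quad\text{on }T_j,\qquad N_j|Q_j|\geq(1-\eta)|Q|.
\end{equation}

We define $A:=\bigcap_jT_j$. By Lemma \ref{le:neck}\eqref{neck:short}, the function $t_j$ maps every connected subset of $A$ into an arc of length less than $\eps_j$. Since $\eps_j\to0$, each of our separating functions is constant on such a subset. Hence $A$ is totally disconnected.

\emph{Step 2: the flat bundles.}
\begin{claim}\label{claim:flat}
There is a flat bundle $E_j$ of rank $N_j$ over $Y_j\wo\Int\mathcal T_j$ with the following properties. Its holonomy along each meridian $\{l\}\x\partial Q_j$ is a reflection. Over $(S^1)^j\x(\R^2\wo\Int Q)$ it is isomorphic to $\mu_Q\otimes\R^{N_j}$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:flat}]
We set $E_0:=\mu_Q$. Suppose that $E_{j-1}$ is given. In the fundamental group of each component of $L_{j-1}\x\partial Q_{j-1}$ the meridian is central. Hence the two eigenspaces of its holonomy form flat subbundles. It follows that over $L_{j-1}\x\partial Q_{j-1}$ we have
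\[E_{j-1}\cong E'\oplus(\ell\otimes\mu_{Q_{j-1}}),\]
where $E'$ and $\ell$ are flat bundles over $L_{j-1}$, and $\ell$ has rank one. We define
\[E_j:=\begin{cases}
E_{j-1}\otimes\R^N&\text{over }S^1\x(Y_{j-1}\wo\Int\mathcal T_{j-1}),\\
(E'\otimes\R^N)\oplus(\ell\otimes F)&\text{over }L_{j-1}\x\big((S^1\x Q_{j-1})\wo\Int K\big).
\end{cases}\]
By Lemma \ref{le:neck}\eqref{neck:flat} the two flat bundles are isomorphic over the common boundary $L_{j-1}\x S^1\x\partial Q_{j-1}$, and we glue them there. A new meridian is constant in $L_{j-1}$. Its holonomy is therefore the identity on the first summand and a reflection on the second. The last property in the claim is inherited from $E_{j-1}$.
\end{proof}

\emph{Step 3: counting.} Let $u:\Sigma\to X$ pierce $T$. Passing to a component with odd winding number, we may assume that $\Sigma$ is connected. Fix $j$, and let $b\in\Int Q_j$ be a regular value of $f_j\circ u$. Its preimage is a finite subset of the interior of $\Sigma$, say with $d$ elements.

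The space $Y_j\wo\Pi_j^{-1}(b)$ deformation retracts onto $Y_j\wo\Int\mathcal T_j$, so $E_j$ extends to it. We pull $E_j$ back under $\Phi_j\circ u$ to the complement of the $d$ points in $\Sigma$.

A small loop around one of these points is mapped to a loop that is freely homotopic to a meridian or its inverse. Its holonomy is thus a reflection. The holonomy along each boundary circle of $\Sigma$ is $\pm\id$. Since $u$ pierces $T$, the product of these signs is $-1$.

Because $\Sigma$ has genus zero, a product of suitable based loops, one for each puncture and each boundary circle, is trivial. Hence $-\id\in O(N_j)$ is a product of $d$ reflections. Such a product fixes a subspace of codimension at most $d$. Therefore
\[d\geq N_j.\]
By Sard's theorem this holds for almost every $b\in Q_j$. The area formula and \eqref{eq:bounds} now give
\[(\kappa+\eta)\area_{T_j}(u)\geq\int_{u^{-1}(T_j)}\big|(f_j\circ u)^*\om_0\big|\geq N_j|Q_j|\geq(1-\eta)|Q|.\]
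So $\area_{T_j}(u)\geq c$ for all $j$. The sets $u^{-1}(T_j)$ decrease to $u^{-1}(A)$, and $u$ has finite area. Hence $\area_A(u)\geq c$. This proves Theorem \ref{thm:area}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:neck}]
\emph{Step 1: one chain.} Choose an even number, at least four, of closed arcs $I_1,I_2,\ldots\subset S^1$ of length less than $\eps$. We require that their interiors cover $S^1$ and that two arcs meet only if they are cyclically consecutive.

For even $i$ let $\Delta_i\subset\{y=0\}$ be a filled ellipse that has $I_i\x\{0\}$ as an axis. For odd $i$ choose $\Delta_i\subset\{x=0\}$ in the same way. The rings $\partial\Delta_i$ are pairwise disjoint. We call their union a \emph{chain}.

We construct a flat bundle of rank two on the complement of the chain. Consider the anticommuting reflections
\[\sigma:=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad\tau:=\begin{pmatrix}0&1\\1&0\end{pmatrix}.\]
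Take the trivial bundle over each of the four sets $S^1\x(\text{quadrant})$. Glue these bundles across the four walls, in the counterclockwise direction, by the following matrices.
\[\begin{array}{c|c|c|c}
&\text{wall}&\text{inside an ellipse}&\text{outside the ellipses}\\ \hline
g_1&x>0,\ y=0&\sigma&-\id\\
g_2&x=0,\ y>0&\tau&\id\\
g_3&x<0,\ y=0&\sigma&\id\\
g_4&x=0,\ y<0&-\tau&\id
\end{array}\]
These matrices are locally constant off the chain. The bundle extends flatly over a point of the axis $S^1\x\{0\}$ if $g_4g_3g_2g_1=\id$ near that point. A point of the axis that is not on the chain lies in an even ellipse only, in an odd ellipse only, or in one of each. The three corresponding products are
\[\sigma\sigma=\id,\qquad(-\tau)\tau(-\id)=\id,\qquad-\tau\sigma\tau\sigma=\id.\]
So the bundle is defined on the whole complement of the chain.

The holonomy around a ring is the quotient of the two entries in a row of the table. This is $\pm\sigma$ or $\pm\tau$, hence a reflection. Far from the axis the only nontrivial gluing matrix is $g_1=-\id$. There the bundle is the sum of two copies of the line bundle with holonomy $-1$ around the axis.

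\emph{Step 2: parallel chains.} Choose $k$ with $2k/(2k+3)\geq1-\eps$. Place $k$ thin disjoint chains in $S^1\x\Int Q$, around $k$ different axes $S^1\x\{\mathrm{pt}\}$. Choose their arcs such that all overlaps of consecutive arcs, in all chains, are pairwise disjoint. Then each $t\in S^1$ lies in at most $k+1$ of the arcs. This remains true after enlarging the arcs slightly.

Let $L$ be the union of the chains, and $K\cong L\x Q'$ a thin tubular neighbourhood of $L$. We rescale the parameter square such that
\[|Q'|=\frac{|Q|}{2k+3}.\]
With $N:=2k$, conditions \eqref{neck:area} and \eqref{neck:short} hold. Condition \eqref{neck:flat} holds for the direct sum of the $k$ bundles from Step 1. Indeed, around a ring of one chain the summands belonging to the other chains have trivial holonomy.

Since $K$ is thin, every fibre of $\nu$ is $C^2$-close to $L$. So $t$ has exactly two critical points on each component of a fibre. It follows that each fibre meets each slice $\{t\}\x Q$ in at most $2k+2$ points. Write $\nu^*\om_0=v\,\om_0+dt\wedge\beta$ and extend $v$ by zero outside $K$. The area formula, applied to the restriction of $\nu$ to a slice, gives
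\begin{equation}\label{eq:slice}
\int_Q|v(t,\cdot)|\,\om_0\leq(2k+2)|Q'|<|Q|\qquad\text{for all }t\in S^1.
\end{equation}

\emph{Step 3: spreading out the strands.} The function $|v|$ is upper semicontinuous and bounded. It is therefore the limit of a decreasing sequence of continuous functions. By \eqref{eq:slice}, monotone convergence, and compactness of $S^1$, one of these functions has all its slice integrals less than $|Q|$. Hence there is a smooth function $\lambda>|v|$ on $S^1\x Q$ whose slice integrals are all less than $|Q|$.

We change $\lambda$ in a thin collar of $S^1\x\partial Q$, disjoint from $K$, so that it stays positive and equals $1$ near the boundary. Then we add a $t$-dependent positive multiple of a bump function, so that every slice integral equals $|Q|$.

Moser's method with a parameter gives diffeomorphisms $G_t$ of $\R^2$ that depend smoothly on $t\in S^1$, are supported in $\Int Q$, and satisfy $G_t^*\om_0=\lambda(t,\cdot)\,\om_0$ on $Q$. We transport $K$, $\nu$, and $F$ by the map $G(t,w):=(t,G_t(w))$. This preserves \eqref{neck:area}, \eqref{neck:short}, and \eqref{neck:flat}. It replaces $v$ by $(v/\lambda)\circ G^{-1}$. So now $|v|\leq1$.

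\emph{Step 4: making $\beta$ small.} Divide $Q$ into $e^2$ equal squares. Over each of them put a copy of the above data, with $Q$ and $Q'$ shrunk by the factor $1/e$ and with $t$ unchanged. Let $K$ be the union of these copies and $F$ the direct sum of their bundles.

This multiplies $N$ by $e^2$ and $|Q'|$ by $e^{-2}$, so \eqref{neck:area} persists. So do \eqref{neck:short} and \eqref{neck:flat}. On each copy the new projection has the form $(t,w)\mapsto e^{-1}\nu(t,ew-w_0)$. Hence $\sup|v|$ is unchanged, while $\sup|\beta|$ is divided by $e$. For a large integer $e$ condition \eqref{neck:form} holds. This proves Lemma \ref{le:neck}.
\end{proof}

\section{Proof of the related result}\label{sec:flex}

\begin{proof}[Proof of Proposition \ref{prop:flex}]
Fix a Riemannian metric on $M$. For every $\delta>0$ the set $A$ is covered by finitely many pairwise disjoint, relatively compact open sets $U_i$ of diameter less than $\delta$.

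To prove (ii), take $\delta<\eps$ and translate the sets $U_i$ into pairwise disjoint balls of radius $\eps$ in $Z_\eps$.

To prove (i), choose points $x_i\in U_i$ and smooth functions $\chi_i:M\to[0,1]$ that are supported in $U_i$ and equal to $1$ near $A\cap U_i$. We define
\[G_t:=H_t\circ\phi_H^t,\qquad H'_t:=\Big(\sum_i\chi_i\cdot\big(G_t-G_t(x_i)\big)\Big)\circ(\phi_H^t)^{-1}.\]
Near $\phi_H^t(A)$ the difference $H'_t-H_t$ is locally constant. Hence the two flows agree on $A$. Since $G$ is uniformly continuous, we have $\Vert H'\Vert<\eps$ for small $\delta$.
\end{proof}

\appendix
\section{Holomorphic spheres in a class of minimal area}

\begin{proof}[Proof of Lemma \ref{le:spheres}]
In each of the cases (a), (b), and (c), the number $\om(B)$ is the least positive value of $\om$ on spherical classes. In case (c) this uses that $1/\delta$ is an integer. Hence every $J$-sphere is simple, and no bubbling can occur. Statement (i) is then Gromov's compactness theorem, see \cite[Chapter 5]{MS}.

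We also use the following facts from \cite[Sections 3.1 and 3.3]{MS}.
\begin{itemize}
\item For a dense set of \emph{regular} $J$, the space $\widetilde{\mathcal M}$ of $J$-spheres is a manifold of dimension $2n+2c_1(B)$.
\item The spaces belonging to two regular structures are cobordant through the spaces belonging to a generic path.
\item An integrable $J$ is regular if for every $J$-sphere $u$ the bundle $u^*TM$ is a sum of line bundles of degree at least $-1$.
\end{itemize}
The last condition holds for the standard complex structure in all three cases.

For regular $J$ the quotient $\mathcal M_k:=\widetilde{\mathcal M}\x_{\mathrm{PSL}_2(\C)}(S^2)^k$ is a closed manifold, by (i) and simplicity. The class in $H_*(M^k;\Z_2)$ represented by the evaluation map $\mathcal M_k\to M^k$ does not depend on the regular $J$. We compute it using the standard structure.

In case (a) the standard evaluation map $\mathcal M_1\to M$ is a diffeomorphism. Hence for every regular $J$ the bundle $\mathcal M_1\to\mathcal M_0$, with its evaluation map, is a sweepout. This proves (ii).

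In case (b) there is one line through any two distinct points. So $\mathcal M_2\to M^2$ has odd degree for every regular $J$. Let $x$ be a regular value of $\mathcal M_1\to M$ and $P$ its preimage, a closed manifold of dimension $2n-2$. Let $\mathcal S\to P$ be the restriction of the $S^2$-bundle $\mathcal M_2\to\mathcal M_1$, and let $\ev$ be evaluation at the second point. If $x'$ is a regular value of $\ev$, then $(x,x')$ is a regular value of $\mathcal M_2\to M^2$ with the same preimages. Hence $\ev$ has odd degree. By Sard's theorem this proves (iii).

In case (c) the standard spheres are the sets $\mathcal E\x\mathrm{pt}$. So $\mathcal M_1\to M$ represents the nonzero class $[\mathcal E\x\T^{2n-4}]$. Thus $J$-spheres exist for every regular $J$, and by (i) for every $J$. This proves (iv).
\end{proof}

\begin{thebibliography}{HKHO}

\bibitem[Ant]{Ant} L.~Antoine, \emph{Sur l'hom\'eomorphie de deux figures et de leurs voisinages}, J. Math. Pures Appl. (8) 4 (1921), 221--325.

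\bibitem[BBK]{BBK} S.~Baader, R.~Blair, and A.~Kjuchukova, \emph{Coxeter groups and meridional rank of links}, Math. Ann. 379 (2021).

\bibitem[Bir]{Bir} P.~Biran, \emph{Lagrangian barriers and symplectic embeddings}, Geom. Funct. Anal. 11 (2001), 407--464.

\bibitem[Bla]{Bla} W.~A.~Blankinship, \emph{Generalization of a construction of Antoine}, Ann. of Math. (2) 53 (1951), 276--297.

\bibitem[Che]{Che} Yu.~V.~Chekanov, \emph{Lagrangian intersections, symplectic energy, and areas of holomorphic curves}, Duke Math. J. 95 (1998), 213--226.

\bibitem[FS]{FS} M.~H.~Freedman and R.~Skora, \emph{Strange actions of groups on spheres}, J. Differential Geom. 25 (1987), 75--98.

\bibitem[Gro85]{Gro85} M.~Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985), 307--347.

\bibitem[Gro10]{Gro10} M.~Gromov, \emph{Singularities, expanders and topology of maps. Part 2: From combinatorics to topology via algebraic isoperimetry}, Geom. Funct. Anal. 20 (2010), 416--526.

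\bibitem[GZ]{GZ} Y.~Guggisberg and F.~Ziltener, \emph{Instantaneous Hamiltonian displaceability and arbitrary symplectic squeezability for critically negligible sets}, arXiv:2408.17444.

\bibitem[HKHO]{HKHO} P.~Haim-Kislev, R.~Hind, and Y.~Ostrover, \emph{On the existence of symplectic barriers}, arXiv:2301.01822.

\bibitem[Ham]{Ham} U.~Hamenst\"adt, \emph{Examples for nonequivalence of symplectic capacities}, arXiv:math/0209052.

\bibitem[HW]{HW} J.~Heinonen and J.-M.~Wu, \emph{Quasisymmetric nonparametrization and spaces associated with the Whitehead continuum}, Geom. Topol. 14 (2010), 773--798.

\bibitem[Kru]{Kru} V.~Krushkal, \emph{Sticky Cantor sets in $\R^d$}, J. Topol. Anal. 10 (2018).

\bibitem[MS]{MS} D.~McDuff and D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., AMS Colloquium Publications 52, 2012.

\bibitem[SSVZ]{SSVZ} K.~Sackel, A.~Song, U.~Varolgunes, and J.~J.~Zhu, \emph{On certain quantifications of Gromov's non-squeezing theorem}, with an appendix by J.~Brendel, arXiv:2105.00586.

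\bibitem[SZ1]{SZ1} J.~Swoboda and F.~Ziltener, \emph{Coisotropic displacement and small subsets of a symplectic manifold}, arXiv:1101.0920.

\bibitem[SZ2]{SZ2} J.~Swoboda and F.~Ziltener, \emph{A symplectically non-squeezable small set and the regular coisotropic capacity}, arXiv:1203.2395.

\bibitem[Ush]{Ush} M.~Usher, \emph{Submanifolds and the Hofer norm}, arXiv:1201.2926.

\end{thebibliography}

\end{document}
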